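\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{defrem}[theorem]{Definition and Remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ocal}{\mathcal O}
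\newcommand{\Scal}{\mathcal S}
\newcommand{\Zcal}{\mathcal Z}
\newcommand{\Zip}{\mathrm{Zip}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Equations for the supersingular locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of Siegel modular forms in characteristic $p$ needed to define the supersingular locus in genus $g$ is exactly $\lceil g^2/2\rceil$. The upper bound comes from a general result on stacks of truncated displays, which also applies to other Newton strata and to proper Shimura varieties of Hodge type. It yields Lefschetz theorems, in the optimal range, for the cohomology and the fundamental group of the supersingular locus.
\end{abstract}

\maketitle

\section*{Introduction}

An elliptic curve in characteristic $p$ is supersingular precisely when one modular form, the Hasse invariant, vanishes on it. For abelian varieties of higher dimension supersingularity is still a closed condition. One may ask how many modular forms it takes to express this condition, and in particular whether the supersingular locus is a set-theoretic complete intersection of modular forms. In this paper we answer both questions for every dimension and every prime.

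Let $\Acal_g$ be the moduli space over $\overline{\FF}_p$ of principally polarized abelian varieties of dimension $g\geq1$ with a level $N$ structure, where $N\geq 3$ is prime to $p$. Let $\Acal_g^*$ be its minimal compactification and let $\Scal_g\subset\Acal_g$ be the supersingular locus.

\begin{introtheorem}[Corollary~\ref{Upper}, Theorem~\ref{Lower}]\label{IntroMain}
\mbox{}
\begin{enumerate}
\item There exist $\lceil g^2/2\rceil$ Siegel modular forms over $\overline{\FF}_p$, all of the same weight, whose common zero locus in $\Acal_g^*$ is $\Scal_g$.
\item No smaller number suffices. More precisely, $\Acal_g^*\setminus\Scal_g$ is not the union of fewer than $\lceil g^2/2\rceil$ open affine subschemes.
\end{enumerate}
\end{introtheorem}

One has $\lceil g^2/2\rceil=\dim\Acal_g-\lfloor g/2\rfloor$, whereas $\dim\Scal_g=\lfloor g^2/4\rfloor$ by Li and Oort \cite{LO}. Hence $\Scal_g$ is a set-theoretic complete intersection of modular forms if and only if $g\leq2$.

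The closest earlier results are the generalized Hasse invariants of Boxer \cite{Box} and of Goldring and Koskivirta \cite{GK}. They provide equations for the Ekedahl--Oort strata, and they give Assertion~(1) for $g\leq2$. For $g\geq3$ the supersingular locus is not a union of such strata. The purity theorems of de Jong and Oort \cite{dJO} and of Vasiu \cite{Vas} control the jumps of the Newton polygon locally, but they do not produce global sections. For $g\geq3$ we know of no earlier bounds besides those valid for every closed subset, namely the codimension from below and $\dim\Acal_g+1$ from above.

The two halves of Theorem~\ref{IntroMain} rest on different techniques: truncation for the upper bound and uniformization for the lower bound.

\subsubsection*{Truncation}

The Newton polygon of a display is determined by a sufficiently deep truncation. Thus $\Scal_g$ is the preimage of a closed subset in a stack of truncated displays. Over a fixed Ekedahl--Oort type this stack is, up to inseparability, the quotient of an affine variety by a group with unipotent identity component. Every non-zero invariant ideal of this variety therefore contains a non-zero invariant function. Multiplying such functions by high powers of the Hasse invariants of the strata, we obtain equations that can distinguish Newton polygons inside an Ekedahl--Oort stratum.

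We use them to cut $\Acal_g^*$ down, one dimension at a time, without ever losing a point of $\Scal_g$. Since the functions are invariant, all intermediate zero loci meet $\Acal_g$ in unions of central leaves. A leaf that is not supersingular has dimension at least $\lfloor g/2\rfloor+1$. So once the part outside $\Scal_g$ has dimension at most $\lfloor g/2\rfloor$, it is empty. For instance, if $g=3$, then five equations leave at most a curve outside $\Scal_3$, and this curve cannot exist because the leaves through its points have dimension at least $2$.

\subsubsection*{Uniformization}

A subvariety defined by few equations has the same cohomology in low degrees as the ambient variety. For the lower bound it therefore suffices to find a class of degree $r=\lfloor g/2\rfloor$ on $\Scal_g$ that does not come from $\Acal_g$. By Rapoport and Zink, $\Scal_g$ is the quotient of a moduli space of $p$-divisible groups by a discrete group, and this group acts freely and cocompactly on a building of dimension $r$. We take a top degree cohomology class of the group, and we detect it on products of $r$ supersingular abelian surfaces.

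\subsection*{General results}

The construction of the equations uses very little about abelian varieties, and we carry it out in an axiomatic setting. Let $G$ be a reductive group scheme over $\ZZ_p$, let $\mu$ be a minuscule cocharacter, and let $\Dcal_m$ be the stack over $\overline{\FF}_p$ of $G$-displays of type $\mu$ truncated at level $m$ (Section~\ref{SecQuot}). For simplicity we state the result here only in the absence of a boundary.

\begin{introtheorem}[Theorem~\ref{General}]\label{IntroGeneral}
Let $Y$ be a projective scheme with an ample line bundle $\omega$ and an open morphism $\zeta\colon Y\to\Dcal_m$. Suppose that every Ekedahl--Oort stratum of $Y$ is the non-vanishing locus, in its closure, of a section of a positive power of $\omega$. Let $Z\subseteq|\Dcal_m|$ be closed, and let $0\leq\delta\leq\dim Y$ be such that the fiber of $\zeta$ through every closed point outside $\zeta^{-1}(Z)$ has dimension at least $\delta$. Then $\zeta^{-1}(Z)$ is the zero locus of $\dim Y-\delta+1$ sections of a power of $\omega$.
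\end{introtheorem}

\subsection*{Further applications}

\subsubsection*{The topology of the supersingular locus}

Oort showed that $\Scal_g$ is connected for $g\geq2$ \cite{Oor01}. This is the case of degree zero in the following Lefschetz theorem. Let $\ell\neq p$ be a prime.

\begin{introtheorem}[Theorem~\ref{Lefschetz}, Theorem~\ref{Sharp}]\label{IntroLefschetz}
Let $g\geq2$.
\begin{enumerate}
\item The restriction map $H^i(\Acal_g,\QQ_\ell)\to H^i(\Scal_g,\QQ_\ell)$ is bijective for $i<\lfloor g/2\rfloor$. For $i=\lfloor g/2\rfloor$ it is injective and not surjective.
\item The map of \'etale fundamental groups $\pi_1(\Scal_g)\to\pi_1(\Acal_g)$ is an isomorphism if and only if $g\geq4$.
\end{enumerate}
\end{introtheorem}

In particular, in degrees less than $\lfloor g/2\rfloor$ the cohomology of $\Scal_g$ is a polynomial ring in the odd Chern classes of the Hodge bundle (Corollary~\ref{Stable}).

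\subsubsection*{Other Newton strata}

We also obtain equations for all closed Newton strata of $p$-rank zero in $\Acal_g$ (Theorem~\ref{Siegel}), and for all closed Newton strata in proper Shimura varieties of Hodge type at odd primes of hyperspecial level (Theorem~\ref{Hodge}). In these cases we prove only the upper bound. Throughout the paper the equations are set-theoretic, and we do not bound their weights.

\tableofcontents

\subsection*{Notation}

We fix a prime $p$, an algebraic closure $k$ of $\FF_p$, and a prime $\ell\neq p$. Unless stated otherwise, schemes and stacks are over $k$. We write $|\mathcal X|$ for the topological space of an algebraic stack $\mathcal X$. Locally closed subsets carry their reduced structure, and zero loci of sections are considered as sets. The empty set has dimension $-1$. Cohomology and fundamental groups of schemes are \'etale. We write $W$ and $W_m$ for the Witt vectors and their truncations.

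\section{Invariant functions on stacks of truncated displays}

\subsection{The quotient description}\label{SecQuot}

Let $G$ be a reductive group scheme over $\ZZ_p$ and let $\mu$ be a minuscule cocharacter of $G_{W(k)}$. We recall the description of truncated $G$-displays as a quotient stack. Such descriptions are due to B\"ultel and Pappas \cite{BP} and to Lau \cite{Lau}. We use the truncations of Hoff \cite{Hof25}, \cite{Hof23}.

For $m\geq1$ let $L_m$ be the smooth connected affine $k$-group $R\mapsto G(W_m(R))$. Let $P\subseteq G_k$ be the parabolic subgroup attached to $\mu$, with the convention that $e\in G(W(k))$ reduces to an element of $P(k)$ if and only if $\mu(p)^{-1}e\mu(p)\in G(W(k))$. Let $E_m\subseteq L_{m+1}$ be the preimage of $P$. There are homomorphisms
\[
\tau,\sigma\colon E_m\longrightarrow L_m,
\]
where $\tau$ is the truncation and $\sigma$ is given on $k$-valued points by applying the Frobenius of $W(k)$ to $\mu(p)^{-1}e\mu(p)$. We let $E_m$ act on $L_m$ by $e\cdot x=\tau(e)x\sigma(e)^{-1}$ and set
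\[
\Dcal_m:=[E_m\backslash L_m].
\]
This is the special fiber of the stack of $(m+1,m)$-truncated displays in the terminology of Hoff. For $G=\GSp_{2g}$ one obtains the above presentation from \cite[Proposition~1.4]{Hof25} by fixing a point of the local model, which here is a flag variety.

The image of $(\tau,\sigma)$ in $G_k\times G_k$ is the zip group $E$, and $\Zip:=[E\backslash G_k]$ is the stack of $G$-zips of type $\mu$. The kernel of $E_m\to E$ lies in the kernel of $L_{m+1}\to G_k$ and hence is unipotent. The truncation $L_m\to G_k$ induces a morphism
\[
\pi\colon\Dcal_m\longrightarrow\Zip.
\]
We call $\pi(x)$ the \emph{type} of a point $x\in|\Dcal_m|$.

\begin{remark}\label{Facts}
We will use the following facts.
\begin{enumerate}
\item The group $E$ has finitely many orbits on $G_k$, and the reduced stabilizer of every point of $G(k)$ has unipotent identity component \cite[Sections~7 and~8]{PWZ}.
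\item The map $\pi\colon|\Dcal_m|\to|\Zip|$ is open and surjective with irreducible fibers. Indeed, $L_m\to G_k$ is smooth and surjective with connected fibers, and the $E$-orbits are irreducible.
\end{enumerate}
\end{remark}

An element of $G(W(k))$ defines a $G$-display of type $\mu$ over $k$, and hence a class in the partially ordered Kottwitz set $B(G)$.

\begin{lemma}\label{FiniteLevel}
If $m$ is sufficiently large, then for every $b\in B(G)$ there is a closed subset $Z_{\leq b}\subseteq|\Dcal_m|$ such that a $G$-display of type $\mu$ over $k$ has class $\leq b$ if and only if its truncation lies in $Z_{\leq b}$.
\end{lemma}

\begin{proof}
For large $m$, the isomorphism class of the display defined by $x\in G(W(k))$ depends only on the image of $x$ in $L_m(k)$. This is the Traverso bound for reductive groups \cite[Section~7.2]{VW}; see also \cite{Vas}. So the condition defines an $E_m(k)$-stable subset of $L_m(k)$. As $G$ is smooth, the universal point of $L_m$ lifts to $G(W(\Ocal(L_m)))$. The subset is therefore closed by the specialization theorem \cite[Theorem~3.6]{RR}.
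\end{proof}

\subsection{Existence of invariant functions}

Group actions of this kind were used by Nicole, Vasiu, and Wedhorn \cite{NVW} to prove purity results for single orbits. We need the following statement about families of orbits.

\begin{proposition}\label{Invariant}
Let $C\subseteq|\Dcal_m|$ be irreducible and closed, let $w$ be the type of its generic point, and consider the open dense substack $C_w:=C\cap\pi^{-1}(w)$ of $C$. For every closed subset $B\subsetneq C$ there is a non-zero regular function on $C_w$ that vanishes on $B\cap C_w$.
\end{proposition}

\begin{proof}
We view $B$, $C$, and $C_w$ as reduced $E_m$-stable subschemes of $L_m$, and $w$ as an orbit $O\subseteq G_k$. Choose $x\in O(k)$. Let $H\subseteq E_m$ be its reduced stabilizer and let $F\subseteq C$ be the reduced fiber over $x$. Then $F$ is affine, and the identity component $H^0$ is unipotent by Remark~\ref{Facts}~(1). Since $E_m\cdot F=C_w$ is dense in $C$, the fiber $F$ is not contained in $B$. Hence the $H$-stable ideal $I\subseteq\Ocal(F)$ of $B\cap F$ is non-zero, and it contains an $H^0$-invariant element $\psi\neq0$.

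All coefficients of the polynomial
\[
\prod_{h\in H/H^0}(t-h\psi)\in\Ocal(F)[t],
\]
except the leading one, are $H$-invariant elements of $I$. They are not all zero, because $\psi$ is a root and is not nilpotent. Let $\varphi$ be a non-zero one. It defines an $E_m$-invariant function on $E_m\times^HF$.

Now $E_m\times^HF$ is the reduced subscheme of $(E_m/H)\times_OC_w$, and $E_m/H\to O$ is a finite universal homeomorphism. Thus $E_m\times^HF\to C_w$ is a finite universal homeomorphism of reduced schemes. For large $s$, the function $\varphi^{p^s}$ is therefore the pullback of a unique function on $C_w$. This function is invariant, non-zero, and vanishes on $B\cap C_w$.
\end{proof}

\section{Equations for preimages of closed substacks}

In this section, $Y^*$ is a projective $k$-scheme with an ample line bundle $\omega$. A \emph{form} is a homogeneous element of positive degree of $R:=\bigoplus_{a\geq0}H^0(Y^*,\omega^{a})$. We have $Y^*=\Proj R$. For a form $f$ we denote by $V(f)$ its zero locus and by $D(f)$ the complement, which is affine.

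\subsection{Principal subsets}

\begin{definition}
A subset of $Y^*$ is called \emph{principal} if it is a closed subset of $D(f)$ for some form $f$.
\end{definition}

\begin{lemma}\label{Principal}
Let $Y'\subseteq Y^*$ be closed.
\begin{enumerate}
\item The non-vanishing locus of a section $h\in H^0(Y',\omega^a)$ with $a>0$ is principal.
\item If $U$ is principal, then so is every closed subset of $U$, and so is the non-vanishing locus of every $\varphi\in\Ocal(U)$.
\item Let $U_1,\dots,U_s$ be pairwise disjoint open subsets of $Y'$ that are principal. Then there is a form $f$ with $Y'\cap D(f)=U_1\cup\dots\cup U_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Serre vanishing a power of $h$ lifts to $Y^*$, which shows (1). The first part of (2) is clear. If $U$ is closed in $D(f)$, then $\varphi$ is the restriction of a function $u/f^j$ on $D(f)$, and its non-vanishing locus is closed in $D(uf)$.

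Let us show (3). Write $U_i=\overline{U_i}\cap D(f_i)$. Then $f_i$ vanishes on the intersection of the closed sets $\overline{U_i}$ and $Y'\setminus U_i$. Hence some power of $f_i$ is a sum $u_i+v_i$ of forms of the same degree, where $u_i$ vanishes on $\overline{U_i}$ and $v_i$ vanishes on $Y'\setminus U_i$. It follows that $Y'\cap D(v_i)=U_i$. After replacing the $v_i$ by powers they have the same degree, and we take $f=\sum_iv_i$.
\end{proof}

\subsection{The general bound}

Let $Y\subseteq Y^*$ be an open subscheme and let $\zeta\colon Y\to\Dcal_m$ be a morphism.

\begin{assumption}\label{Ass}
\mbox{}
\begin{enumerate}
\item[(a)] The map $\zeta\colon|Y|\to|\Dcal_m|$ is open.
\item[(b)] The map $\pi\circ\zeta$ extends to a continuous map $\eps\colon|Y^*|\to|\Zip|$ all of whose fibers are principal.
\item[(c)] We are given an open subset $\Omega\subseteq|\Zip|$ with $\eps(Y^*\setminus Y)\subseteq\Omega\subseteq\eps(Y)$.
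\end{enumerate}
\end{assumption}

If $Y=Y^*$, one can take $\Omega=\emptyset$. We now fix a closed subset $Z\subseteq|\Dcal_m|$ that does not meet $\pi^{-1}(\Omega)$.

\begin{defrem}\label{Admissible}
A closed subset $T\subseteq|\Dcal_m|$ is called \emph{admissible} if $Z\subseteq T$ and if $T\cap\pi^{-1}(\Omega)$ is a union of fibers of $\pi$. In this case we set
\[
\Sigma_T:=\{w\in|\Zip|\ ;\ \pi^{-1}(w)\subseteq T\},\qquad Y(T):=\zeta^{-1}(T)\cup\eps^{-1}(\Sigma_T).
\]
Clearly $Y(T)\cap Y=\zeta^{-1}(T)$. Moreover, $Y(T)$ is closed in $Y^*$. Indeed, $\Sigma_T$ is closed because $\pi$ is open. The set $Y':=Y^*\setminus\eps^{-1}(\Omega)$ is closed in $Y^*$ and contained in $Y$. Since $T$ is admissible, $Y(T)$ is the union of the two closed sets $\zeta^{-1}(T)\cap Y'$ and $\eps^{-1}(\Sigma_T)$.
\end{defrem}

\begin{proposition}\label{Step}
Let $T$ be admissible. Then there exist an admissible subset $T'\subseteq T$ and a form $f$ such that $T\setminus T'$ is dense in $T\setminus Z$ and such that
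\[
Y(T')=Y(T)\cap V(f).
\]
\end{proposition}

\begin{proof}
Let $C$ be an irreducible component of $T$ whose generic point has a type $w\in\Omega$. Then the irreducible set $\pi^{-1}(w)$ lies in $T$ and contains the generic point of $C$. As $\pi$ is open, we find
\begin{equation}\label{EqComp}
C=\overline{\pi^{-1}(w)}=\pi^{-1}\bigl(\overline{\{w\}}\bigr).
\end{equation}

Now let $C_1,\dots,C_s$ be the irreducible components of $T$ that are not contained in $Z$, and let $w_i$ be the type of the generic point of $C_i$. Let $B_i\subsetneq C_i$ be the set of points that lie in $Z$ or in another component of $T$. For each $i$ we define a non-empty open subset $V_i\subseteq C_i\setminus B_i$ and a principal subset $U_i\subseteq Y^*$.

Suppose first that $w_i\notin\Omega$. Let $V_i$ be the non-vanishing locus of a function on $C_i\cap\pi^{-1}(w_i)$ as given by Proposition~\ref{Invariant} for $B=B_i$, and set $U_i:=\zeta^{-1}(V_i)$. The principal set $\eps^{-1}(w_i)$ is contained in $Y$, and $U_i$ is the non-vanishing locus of a regular function on its closed subset $\eps^{-1}(w_i)\cap\zeta^{-1}(C_i)$. So $U_i$ is principal by Lemma~\ref{Principal}~(2).

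Suppose next that $w_i\in\Omega$. We set $V_i:=\pi^{-1}(w_i)$ and $U_i:=\eps^{-1}(w_i)$. By \eqref{EqComp} the set $V_i$ is open in $C_i$, and it does not meet $Z$. If a component $C$ of $T$ meets $V_i$, then the type of its generic point specializes to $w_i$ and hence lies in $\Omega$. By \eqref{EqComp} we get $V_i\subseteq C$, so $C=C_i$. Thus $V_i$ does not meet $B_i$.

The sets $V_i$ are open in $T$ and pairwise disjoint. In both cases $T\setminus V_i$ is admissible and $U_i=Y(T)\setminus Y(T\setminus V_i)$; here we use that all points of $Y^*\setminus Y$ are mapped to $\Omega$. Hence the $U_i$ are open in $Y(T)$, and they are pairwise disjoint. The set $T':=T\setminus\bigcup_iV_i$ is admissible, $\bigcup_iV_i$ is dense in $T\setminus Z$, and $Y(T')=Y(T)\setminus\bigcup_iU_i$. We conclude by Lemma~\ref{Principal}~(3).
\end{proof}

\begin{theorem}\label{General}
Suppose that Assumption~\ref{Ass} holds, and let $Z\subseteq|\Dcal_m|$ be closed and disjoint from $\pi^{-1}(\Omega)$. Let $0\leq\delta\leq\dim Y$ be an integer such that
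\[
\dim\zeta^{-1}(\zeta(y))\geq\delta\qquad\text{for all $y\in Y(k)$ with $\zeta(y)\notin Z$.}
\]
Then $\zeta^{-1}(Z)$ is the common zero locus in $Y^*$ of $\dim Y-\delta+1$ forms of the same degree.
\end{theorem}

\begin{proof}
Start with $T_0:=|\Dcal_m|$, for which $Y(T_0)=Y^*$. Proposition~\ref{Step} yields admissible sets $T_0\supseteq T_1\supseteq\cdots$ and forms $f_1,f_2,\dots$ with
\[
Y(T_j)=V(f_1)\cap\dots\cap V(f_j).
\]
Set $Y_j:=\zeta^{-1}(T_j\setminus Z)$. The map $Y_j\to T_j\setminus Z$ is open by Assumption~\ref{Ass}~(a), and the preimage of a dense set under an open map is dense. Hence $Y_{j+1}$ is closed and nowhere dense in $Y_j$. For $c:=\dim Y-\delta+1$ it follows that $\dim Y_c<\delta$. But $Y_c$ is a union of fibers of $\zeta$ over points outside $Z$. So it has no $k$-valued point and is empty. This shows $Y(T_c)\cap Y=\zeta^{-1}(Z)$.

Suppose that $Y(T_c)$ contains a point $y\notin Y$. Then $w:=\eps(y)$ lies in $\Omega$, and $\pi^{-1}(w)\subseteq T_c\setminus Z$. As $w\in\eps(Y)$, this contradicts $Y_c=\emptyset$. Hence $Y(T_c)=\zeta^{-1}(Z)$. Finally we replace $f_1,\dots,f_c$ by powers of the same degree.
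\end{proof}

\section{Equations for Newton strata}

\subsection{The Siegel case}\label{SecSiegel}

Fix $N\geq3$ prime to $p$ and a primitive $N$-th root of unity in $k$. Let $\Acal_g$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. It is smooth and irreducible of dimension $g(g+1)/2$. Its minimal compactification $\Acal_g^*$ is a normal projective variety on which the Hodge line bundle $\omega$ is ample \cite[Chapter~V]{FC}. A \emph{Siegel modular form} of weight $a>0$ is a section of $\omega^a$ over $\Acal^*_g$.

We view a symmetric Newton polygon as a convex function $\xi\colon[0,2g]\to[0,g]$. The closed Newton stratum $\Acal_g^{\xi}\subseteq\Acal_g$ consists of the points whose Newton polygon lies on or above $\xi$. For $\xi(t)=t/2$ we obtain $\Scal_g$. The \emph{central leaf} through $y\in\Acal_g(k)$ is the locus where the polarized $p$-divisible group is geometrically isomorphic to that of $y$. By Oort \cite{Oor09}, if $y$ has Newton polygon $\xi$, then this leaf has dimension
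\begin{equation}\label{EqLeaf}
d(\xi):=\sum_{j=1}^g\bigl(j-2\xi(j)\bigr).
\end{equation}

\begin{theorem}\label{Siegel}
Let $\xi$ be a symmetric Newton polygon of $p$-rank zero. Let $\delta$ be the minimum of $d(\xi')$, where $\xi'$ runs through the symmetric Newton polygons that do not lie on or above $\xi$. Then $\Acal_g^\xi$ is the common zero locus in $\Acal_g^*$ of $g(g+1)/2-\delta+1$ Siegel modular forms of the same weight.
\end{theorem}

\begin{proof}
We apply Theorem~\ref{General} with $G=\GSp_{2g}$, $Y=\Acal_g$, and $Y^*=\Acal_g^*$. Choose $m$ as in Lemma~\ref{FiniteLevel}. The display of the universal abelian scheme defines a morphism $\zeta\colon\Acal_g\to\Dcal_m$, which is smooth by \cite[Theorem~1.5]{Hof25}. This gives Assumption~\ref{Ass}~(a).

The fibers of $\pi\circ\zeta$ are the Ekedahl--Oort strata. They are all non-empty, and they extend to $\Acal_g^*$ \cite{Oor01}: the type of a boundary point given by an abelian variety $X$ of dimension $h<g$ is the type of the product of $X$ and $g-h$ ordinary elliptic curves. This defines $\eps$. By Boxer \cite[Section~1.5 and Chapter~6]{Box}, for every $w$ the set $\eps^{-1}(\overline{\{w\}})$ is closed and carries a section of a positive power of $\omega$ with non-vanishing locus $\eps^{-1}(w)$; see also \cite[Section~I.2]{GK}. So (b) holds by Lemma~\ref{Principal}~(1). For (c) we let $\Omega$ be the open set of types of positive $p$-rank.

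By Lemma~\ref{FiniteLevel} we have $\Acal_g^\xi=\zeta^{-1}(Z)$ for $Z=Z_{\leq b}$, where $b$ corresponds to $\xi$. Since $\xi$ has $p$-rank zero, $Z$ does not meet $\pi^{-1}(\Omega)$. The fiber of $\zeta$ through $y$ contains the central leaf through $y$, so the hypothesis on $\delta$ holds by \eqref{EqLeaf}.
\end{proof}

\begin{corollary}\label{Upper}
The supersingular locus $\Scal_g$ is the common zero locus in $\Acal_g^*$ of $\lceil g^2/2\rceil$ Siegel modular forms of the same weight.
\end{corollary}

\begin{proof}
We have $g(g+1)/2-\lfloor g/2\rfloor=\lceil g^2/2\rceil$. So it suffices to show that $d(\xi)\geq\lfloor g/2\rfloor+1$ if $\xi$ is not supersingular.

The function $\Delta(t):=t-2\xi(t)$ is concave with $\Delta(0)=0$. Let $1\leq a\leq g$ be the number of slopes of $\xi$ less than $1/2$. Then $\xi$ has a break point at $a$, so $\Delta(a)$ is a positive integer, and $\Delta$ is constant on $[a,g]$. Hence $\Delta(g)\geq1$, and concavity gives $\Delta(j)\geq j/g$ for $1\leq j\leq g$. Thus $d(\xi)\geq(g+1)/2$. As $d(\xi)$ is an integer, the claim follows.
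\end{proof}

\begin{remark}
The forms can be chosen of level one. Indeed, $\zeta$ and $\eps$ do not depend on the level structure, so the sets $Y(T_j)$ in the proof of Theorem~\ref{General} are stable under $\Sp_{2g}(\ZZ/N\ZZ)$. We may therefore replace each $f_j$ by the product of its translates.
\end{remark}

\subsection{Proper Shimura varieties of Hodge type}

Let $p>2$. Consider a Shimura variety of Hodge type with hyperspecial level $G(\ZZ_p)$ at $p$ and sufficiently small level away from $p$. Let $Y$ be the geometric special fiber of its canonical integral model, and suppose that $Y$ is proper. Then the Hodge line bundle $\omega$ is ample. For $b\in B(G,\mu)$ let $\nu_b$ be the dominant Newton point and let $Y^{\leq b}$ be the closed Newton stratum. Let $2\rho$ be the sum of the positive roots.

\begin{theorem}\label{Hodge}
Let $b\in B(G,\mu)$ be different from the maximal element, and set
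\[
\delta:=\min\{\langle2\rho,\nu_{b'}\rangle\ ;\ b'\in B(G,\mu),\ b'\not\leq b\}.
\]
Then $Y^{\leq b}$ is the common zero locus of $\dim Y-\delta+1$ sections of a power of $\omega$. In particular, $H^i(Y,\QQ_\ell)\to H^i(Y^{\leq b},\QQ_\ell)$ is bijective for $i<\delta-1$ and injective for $i=\delta-1$.
\end{theorem}

\begin{proof}
There is a smooth morphism $\zeta\colon Y\to\Dcal_m$ given by the truncated $G$-display of the universal abelian scheme \cite{Hof23}. Every Ekedahl--Oort stratum is the non-vanishing locus of a section of a positive power of $\omega$ on its closure \cite[Corollary~I.2.3]{GK}. The central leaves in the Newton stratum of $b'$ have dimension $\langle2\rho,\nu_{b'}\rangle$ \cite{Kim}. Hence Theorem~\ref{General} applies with $\Omega=\emptyset$ and $Z=Z_{\leq b}$. The last assertion follows from Proposition~\ref{AppCoh}, applied to the connected components of $Y$.
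\end{proof}

\section{The topology of the supersingular locus}

We return to the notation of Section~\ref{SecSiegel} and set $r:=\lfloor g/2\rfloor$.

\subsection{Lefschetz theorems}

\begin{theorem}\label{Lefschetz}
\mbox{}
\begin{enumerate}
\item Let $\Fcal$ be a locally constant constructible sheaf of $\ZZ/\ell^a\ZZ$-modules or a lisse $\QQ_\ell$-sheaf on $\Acal_g$. Then $H^i(\Acal_g,\Fcal)\to H^i(\Scal_g,\Fcal)$ is bijective for $i<r$ and injective for $i=r$.
\item For $g\geq4$ the map $\pi_1(\Scal_g)\to\pi_1(\Acal_g)$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
By Corollary~\ref{Upper}, $\Scal_g$ is the zero locus in $\Acal_g^*$ of $\dim\Acal_g-r$ sections of an ample line bundle. Now apply Proposition~\ref{AppCoh} and Proposition~\ref{AppPi}.
\end{proof}

The lift of $\Acal_g$ to $W(k)$ is the complement of a relative normal crossings divisor in a smooth proper toroidal compactification \cite[Chapter~IV]{FC}. Hence
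\begin{equation}\label{EqCompare}
H^i(\Acal_g,\QQ_\ell)\cong H^i(\Sp_{2g}(\ZZ,N),\QQ_\ell),
\end{equation}
where $\Sp_{2g}(\ZZ,N)$ is the principal congruence subgroup. For $i<g-1$ the right-hand side is given by Borel's stability theorem \cite{Bor}, with the range taken from \cite{Tsh}. Let $\lambda_j$ be the $j$-th Chern class of the Hodge bundle. We obtain:

\begin{corollary}\label{Stable}
The map $\QQ_\ell[\lambda_1,\lambda_3,\lambda_5,\dots]\to H^*(\Scal_g,\QQ_\ell)$ is bijective in degrees less than $r$.
\end{corollary}

\subsection{Cohomology classes from the building}

Fix a supersingular elliptic curve $X_0$ over $k$ with a level $N$ structure and set $\Ocal:=\End(X_0)$. We endow $X_0^g$ with the product polarization and the product level structure. The self-quasi-isogenies of $X_0^g$ that preserve the polarization form an algebraic group $U_g$ over $\QQ$, the unitary group of the standard hermitian form of rank $g$ over the quaternion algebra $\Ocal\otimes\QQ$. It is a form of $\Sp_{2g}$ that is compact over $\mathbb R$ and has rank $r$ over $\QQ_p$. Set
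\[
\Gamma_g:=\{\gamma\in U_g(\QQ)\cap M_g(\Ocal[1/p])\ ;\ \gamma\equiv1\bmod N\}.
\]
This is a discrete cocompact subgroup of $U_g(\QQ_p)$, and it is torsion free because $N\geq3$. So it acts freely and cocompactly on the Bruhat--Tits building $\Bcal_g$ of $U_g$ over $\QQ_p$, which is contractible of dimension $r$. In particular $\Gamma_1$ is trivial, and $\Gamma_2$ is a non-trivial free group. Block diagonal matrices give an embedding $\Gamma_2^r\to\Gamma_g$.

\begin{lemma}\label{Building}
For $g\geq2$ the restriction map $H^r(\Gamma_g,\QQ_\ell)\to H^r(\Gamma_2^r,\QQ_\ell)$ is surjective.
\end{lemma}

The use of involutions in the following proof is familiar from the construction of embedded totally geodesic cycles in locally symmetric spaces \cite{Mil}.

\begin{proof}
Let $H\subseteq U_g$ be the block diagonal subgroup $U_2^r$ if $g$ is even, and $U_2^r\times U_1$ if $g$ is odd. Let $\Sigma\subset H(\QQ)$ be the finite group of matrices that are $\pm1$ on each block. Then $H$ is the centralizer of $\Sigma$, the group $\Sigma$ normalizes $\Gamma_g$, and $\Gamma_g\cap H(\QQ)=\Gamma_2^r$.

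The building of $H$ is $\Bcal_2^r$, and there is a continuous $H(\QQ_p)$-equivariant injection $\Bcal_2^r\to\Bcal_g$ \cite{Lan}. As $\Sigma$ is central in the semisimple group $H$, it fixes the image pointwise. Suppose that $x$ and $\gamma x$ both lie in the image for some $\gamma\in\Gamma_g$. For $s\in\Sigma$ the element $\gamma^{-1}s\gamma s^{-1}\in\Gamma_g$ then fixes $x$, so it is trivial. Hence $\gamma\in\Gamma_2^r$. This shows that the map of compact spaces
\[
\Gamma_2^r\backslash\Bcal_2^r\longrightarrow\Gamma_g\backslash\Bcal_g
\]
is a closed embedding. The complement of its image has dimension at most $r$, so it has no compactly supported cohomology in degree $r+1$. Therefore restriction is surjective in degree $r$. The two quotients are classifying spaces of the two groups, and the lemma follows.
\end{proof}

Let $\Mcal_g$ be the reduced Rapoport--Zink space of principally polarized $p$-divisible groups together with a quasi-isogeny from $X_0^g[p^\infty]$ that preserves the polarizations. The uniformization theorem \cite[Theorem~6.30]{RZ} says that the natural map
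\begin{equation}\label{EqUnif}
\Mcal_g\longrightarrow\Scal_g
\end{equation}
is an \'etale $\Gamma_g$-torsor over an open and closed subscheme.\footnote{The restriction $p\neq2$ for polarized data in \cite{RZ} serves to bring polarized lattice chains into a normal form. For a perfect alternating form, which is the case at hand, this is possible for every $p$.} For $g\geq2$ this subscheme is all of $\Scal_g$, since $\Scal_g$ is connected by Theorem~\ref{Lefschetz}. The torsor defines ring homomorphisms from $H^*(\Gamma_g,\ZZ/\ell^a\ZZ)$ to $H^*(\Scal_g,\ZZ/\ell^a\ZZ)$. As $\Gamma_g$ has a finite classifying space, we obtain in the limit
\[
c_g\colon H^*(\Gamma_g,\QQ_\ell)\longrightarrow H^*(\Scal_g,\QQ_\ell).
\]

\begin{theorem}\label{Sharp}
For $g\geq2$ the restriction map $H^r(\Acal_g,\QQ_\ell)\to H^r(\Scal_g,\QQ_\ell)$ is not surjective. In particular, $\pi_1(\Scal_g)\to\pi_1(\Acal_g)$ is not an isomorphism for $g=2,3$.
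\end{theorem}

\begin{proof}
Choose a surjective homomorphism $\alpha\colon\Gamma_2\to\ZZ$ and view it as an element of $H^1(\Gamma_2,\QQ_\ell)$. The scheme $\Mcal_2$ is connected. This is a special case of \cite[Theorem~1.1]{CKV}, by which the connected components of the basic affine Deligne--Lusztig variety for $\GSp_4$ are distinguished by the height of the quasi-isogeny. Hence the $\ZZ/\ell^a\ZZ$-coverings of $\Scal_2$ defined by $\alpha$ are connected for all $a$, and $c_2(\alpha)\neq0$.

By Lemma~\ref{Building} there is a class $\beta\in H^r(\Gamma_g,\QQ_\ell)$ whose restriction to $\Gamma_2^r$ is the external product $\alpha^{\otimes r}$. Let
\[
\iota\colon\Acal_2^r\longrightarrow\Acal_g
\]
be the morphism that sends $(X_1,\dots,X_r)$ to $X_1\times\dots\times X_r$, with an additional factor $X_0$ if $g$ is odd. It maps $\Scal_2^r$ to $\Scal_g$. This map is covered by the analogous map $\Mcal_2^r\to\Mcal_g$, which is equivariant for $\Gamma_2^r\to\Gamma_g$. Therefore
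\[
\iota^*c_g(\beta)=c_2(\alpha)^{\otimes r},
\]
and this is a non-zero element of the K\"unneth summand $H^1(\Scal_2,\QQ_\ell)^{\otimes r}$ of $H^r(\Scal_2^r,\QQ_\ell)$.

If $c_g(\beta)$ were the restriction of a class on $\Acal_g$, then $c_2(\alpha)^{\otimes r}$ would lie in the image of $H^1(\Acal_2,\QQ_\ell)^{\otimes r}$. But $H^1(\Acal_2,\QQ_\ell)=0$ by \eqref{EqCompare}, since $\Sp_4(\ZZ,N)$ has Kazhdan's property~(T). The last assertion is a consequence of the case $r=1$.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{Lower}
The scheme $\Acal_g^*\setminus\Scal_g$ is not the union of fewer than $\lceil g^2/2\rceil$ open affine subschemes. In particular, $\Scal_g$ is not the common zero locus in $\Acal_g^*$ of fewer than $\lceil g^2/2\rceil$ Siegel modular forms.
\end{theorem}

\begin{proof}
This is clear for $g=1$. For $g\geq2$, a covering by at most $\dim\Acal_g-r-1$ open affine subschemes would make $H^r(\Acal_g,\QQ_\ell)\to H^r(\Scal_g,\QQ_\ell)$ bijective by Proposition~\ref{AppCoh}. This contradicts Theorem~\ref{Sharp}.
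\end{proof}

\begin{remark}
Nothing is gained by allowing additional common zeros in the boundary. The zero locus of fewer than $\dim\Acal_g$ modular forms is connected \cite[Expos\'e~XIII]{SGA2}, whereas $\Scal_g$ and $\Acal_g^*\setminus\Acal_g$ are disjoint closed sets.
\end{remark}

\appendix

\section{Lefschetz theorems for subvarieties with few equations}

The two results in this appendix are variants of theorems of Grothendieck \cite{SGA2}; for the fundamental group see also Cutkosky \cite{Cut}. We include proofs because we need to allow arbitrary singularities away from the subvariety.

Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field $K$ of characteristic different from $\ell$. Let $X^\circ\subseteq X$ be a smooth open dense subscheme, and let $S\subseteq X^\circ$ be closed in $X$.

\begin{proposition}\label{AppCoh}
Suppose that $U:=X\setminus S$ is the union of $c$ open affine subschemes. Let $\Fcal$ be a locally constant constructible sheaf of $\ZZ/\ell^a\ZZ$-modules or a lisse $\QQ_\ell$-sheaf on $X^\circ$. Then $H^i(X^\circ,\Fcal)\to H^i(S,\Fcal)$ is bijective for $i<n-c$ and injective for $i=n-c$.
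\end{proposition}

\begin{proof}
Let $j\colon X^\circ\to X$ be the inclusion. As $X$ is proper, there is a distinguished triangle
\[
R\Gamma_c(U,Rj_*\Fcal)\longrightarrow R\Gamma(X^\circ,\Fcal)\longrightarrow R\Gamma(S,\Fcal).
\]
Since $X^\circ$ is smooth, $H^i_c(U,Rj_*\Fcal)$ is dual to $H^{2n-i}(U,j_!\Fcal^\vee(n))$. By Artin's vanishing theorem and the spectral sequence of the covering, constructible sheaves on $U$ have no cohomology in degrees greater than $n+c-1$. Hence $H^i_c(U,Rj_*\Fcal)=0$ for $i\leq n-c$.
\end{proof}

\begin{proposition}\label{AppPi}
Suppose that $S$ is the common zero locus in $X$ of sections $f_1,\dots,f_c$ of an ample line bundle $\Lcal$, where $1\leq c\leq n-2$. Then $S$ is connected and $\pi_1(S)\to\pi_1(X^\circ)$ is an isomorphism.
\end{proposition}

\begin{proof}
We may assume that $\Lcal$ is very ample. On an irreducible projective variety of dimension $n$, the zero locus of fewer than $n$ sections of an ample line bundle is connected \cite[Expos\'e~XIII]{SGA2}. Applying this to the normalization of $X$ in every connected finite \'etale covering of $X^\circ$, we see that $S$ is connected and that $\pi_1(S)\to\pi_1(X^\circ)$ is surjective. It remains to show injectivity.

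\emph{First case: $\dim S=n-c$.} We can complete $f_1,\dots,f_c$ to a system of $n+1$ sections without common zeros. They define a finite surjective morphism $\phi\colon X\to\PP^n$ with $S=\phi^{-1}(\Lambda)$ for a linear subspace $\Lambda$ of dimension $n-c\geq2$. Choose an open neighborhood $V$ of $\Lambda$ with $\phi^{-1}(V)\subseteq X^\circ$. Then $\phi$ is flat over $V$.

A finite \'etale covering $S'\to S$ lifts to the formal completion of $X$ along $S$. Its direct image under $\phi$ is a locally free algebra on the completion of $\PP^n$ along $\Lambda$. The pair $(\PP^n,\Lambda)$ satisfies the effective Lefschetz condition \cite[Chapter~IV, Theorem~1.5]{Har}: vector bundles on this completion, and maps between them, extend uniquely to sufficiently small neighborhoods of $\Lambda$. After shrinking $V$, our algebra is therefore the completion of a finite $\phi_*\Ocal_X$-algebra on $V$. The corresponding finite scheme over $\phi^{-1}(V)$ is \'etale over the points of $S$, and so it is \'etale after shrinking $V$ again. The set $\PP^n\setminus V$ does not meet $\Lambda$, hence it has dimension at most $c-1\leq n-3$. By purity of the branch locus, the covering extends to $X^\circ$. Thus every finite \'etale covering of $S$ comes from $X^\circ$, which proves injectivity.

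\emph{The general case.} Let $B$ be the affine space of $c$-tuples of sections of $\Lcal$, let $\Zcal\subseteq X\times B$ be the universal zero scheme, and let $q\colon\Zcal\to B$ be the projection, which is proper and surjective. Then $\Zcal$ is a vector bundle over $X$. Matrices of size $c\times n$ and rank less than $c$ form a subset of codimension $n-c+1$. As $\Lcal$ is very ample, it follows that, in the part of $\Zcal$ over $X^\circ$, the morphism $q$ is smooth outside a closed subset of codimension $n-c+1\geq2$.

Let $B_0$ be the henselization of $B$ at $(f_1,\dots,f_c)$ and set $\Zcal_0:=\Zcal\times_BB_0$. By properness, $\Zcal_0$ lies over $X^\circ$ and hence is regular, and $\pi_1(S)=\pi_1(\Zcal_0)$. Let $\Zcal'\to\Zcal_0$ be a connected finite \'etale covering and let $\Zcal'\to B'\to B_0$ be the Stein factorization. Then $\Zcal'$ is regular and integral, so $B'$ is normal and integral.

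Let $y\in B'$ be a point of codimension $1$. Then $\Zcal'$ is flat over the discrete valuation ring $\Ocal_{B',y}$. A generic point $z$ of the fiber over $y$ has codimension $1$ in $\Zcal'$, so $\Zcal'\to B_0$ is smooth at $z$. Since $\Zcal'\to B'$ is flat at $z$, the finite morphism $B'\to B_0$ is smooth, and thus \'etale, at $y$. By purity $B'\to B_0$ is \'etale. As $B_0$ is strictly henselian, we get $B'=B_0$. Therefore the geometric generic fiber of $\Zcal'$ is connected. In other words, if $\tilde S$ denotes the geometric generic fiber of $\Zcal_0$, defined over an algebraically closed field $\tilde K$, then
\[
\pi_1(\tilde S)\longrightarrow\pi_1(\Zcal_0)=\pi_1(S)
\]
is surjective.

It now suffices to show that the composition $\pi_1(\tilde S)\to\pi_1(X^\circ_{\tilde K})\to\pi_1(X^\circ)$ is injective. The first map is bijective by the first case, since $\dim\tilde S=n-c$. For the second map, let $S_1$ be the fiber of $q$ over a general point of $B(K)$. It is contained in $X^\circ$ and has dimension $n-c$. By the first case, applied over $K$ and over $\tilde K$, the second map is identified with $\pi_1(S_{1,\tilde K})\to\pi_1(S_1)$. This is bijective because $S_1$ is proper.
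\end{proof}

\end{document}
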